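\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title[Liv\v sic regularity without uniform hyperbolicity]{Liv\v sic regularity for random dynamics without uniform hyperbolicity}
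\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Liv\v sic regularity theorem for i.i.d.\ compositions of volume-preserving diffeomorphisms of a closed manifold. We assume only that the system and its inverse expand covectors on average, an open condition which requires no invariant splitting. We show that every measurable invariant section of every smooth linear cocycle over such a system is $C^\infty$. There is no integrability assumption on the section, and no assumption on the bunching or the Lyapunov exponents of the cocycle. In this generality the statement is false for Anosov diffeomorphisms. It follows that measurable transfer maps of coboundaries with values in any linear Lie group are smooth and non-random, and that the asymptotic variance of Birkhoff sums vanishes only for smooth coboundaries. We also obtain a smooth version of Zimmer's cocycle superrigidity for lattice actions in this class.
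\end{abstract}
\maketitle

\section{Introduction}

Let $T$ preserve a probability measure on a space $X$, and let $G$ be a Lie group. Two cocycles $F,B\colon X\to G$ are \emph{cohomologous} when
\begin{equation}\label{coh}
F(x)=H(Tx)B(x)H(x)^{-1}
\end{equation}
almost everywhere, for some measurable \emph{transfer map} $H\colon X\to G$. Ergodic theory often produces such an $H$, for instance when a variance vanishes or through superrigidity, but it produces only a measurable one. The Liv\v sic regularity problem asks whether $H$ is as regular as $F$ and $B$.

For $G=\R$ and $T$ Anosov, the answer is positive in the H\"older category by Liv\v sic \cite{Liv} and in the smooth category by de la Llave, Marco and Moriy\'on \cite{LMM}. Wilkinson \cite{Wil} treated accessible partially hyperbolic maps under bunching conditions. Two obstacles limit further extensions. The first is the loss of uniformity: over a non-uniformly hyperbolic system, a measurable solution need not be H\"older on the whole space \cite{Pol}. The second is the growth of non-commutative cocycles. Over a uniformly hyperbolic base, measurable solutions of \eqref{coh} are H\"older when $B$ is bounded or uniformly quasiconformal \cite{Sad,But}; see \cite{KS} for recent results with $B$ constant. For general $B$ they can be discontinuous \cite{PW}, and continuous solutions can fail to be smooth \cite{dlL}.

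Backes, Dragi\v cevi\'c and Hafouta \cite{BDH}, following a transfer operator argument of Morris, recently proved Liv\v sic regularity for random and sequential systems with $G=\R$. Their applications concern piecewise expanding maps, subshifts of finite type, and small perturbations of one hyperbolic map. In these examples the regularity comes from hyperbolicity that is present along every realization of the noise.

We show that the noise can itself be the source of regularity, and that it then removes both obstacles. We consider i.i.d.\ compositions of volume-preserving diffeomorphisms which are \emph{coexpanding on average} in both time directions (Definition~\ref{coexp}). The individual maps may have elliptic islands, the Lyapunov exponents may include zero, and the manifold is arbitrary. Our first main result, Theorem~\ref{MT}, says that
\begin{quote}
\emph{over such a system, every measurable invariant section of every smooth linear cocycle is smooth.}
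\end{quote}
Our second main result, Theorem~\ref{MT2}, applies this to \eqref{coh} for an arbitrary closed subgroup $G$ of $\GL(q,\R)$. If $B$ is trivial or takes values in a compact group, then every measurable transfer map is independent of the noise and smooth. For arbitrary $B$, every measurable transfer map that is independent of the noise is smooth. Corollary~\ref{var} characterizes the vanishing of the asymptotic variance, and Corollary~\ref{super} is the application to superrigidity.

The closest work on this class of systems is that of DeWitt and Dolgopyat \cite{DD}, who proved an essential spectral gap on Sobolev spaces of small index; see also \cite{BFPS}. Their $L^2$ result is one of our tools. Ergodicity was proved under an additional hyperbolicity hypothesis in \cite{DDZ}. We do not assume it, since it follows from the case of the trivial cocycle. The principle that a large group forces regularity appears in the work of Gorodnik, Hitchman and Spatzier \cite{GHS} on continuous conjugacies near algebraic actions. To our knowledge, smoothness of measurable solutions was not known for coexpanding systems even when $G=\R$. Our theorems use independence, invertibility and smoothness, so they do not contain the results of \cite{BDH}, which allow general ergodic or sequential driving.

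\subsection{Outline of the proof}
Let $v$ be a measurable invariant section. A spectral gap gives only $v\in L^p$ for some small $p>0$, so $v$ is not known to be a distribution. We therefore measure its regularity by approximation in $L^p$ with $p<1$.

The first step gives a positive order of regularity. If $g$ is a bounded Lipschitz function of $v$, then the images of $g$ under words of length $n$ are close to combinations of a few fixed functions, with slowly varying coefficients. On the other hand, different words send the high frequencies of $g$ to different places in phase space. The two facts are compatible only if $g$ has little mass at high frequencies.

The second step multiplies the order of regularity by a fixed factor. At scale $\rho$ we use a bounded number of words of length $n\approx c\log(1/\rho)$. Every displacement is a sum of displacements each contracted by one of these words, which replaces the stable and unstable foliations in Journ\'e's lemma \cite{Jou}. The cocycle could cancel this gain. However, over a symmetric random walk no vector is contracted on average, outside an exponentially small set of base points. We absorb that set by decreasing $p$. After finitely many steps the gain beats the worst growth of the cocycle, and from then on $p$ stays fixed.

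\section{Linear cocycles over random dynamics}

\subsection{Setting}\label{setting}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d$, with normalized volume $m$. Let $(A,\mu)$ be a standard probability space, and let $a\mapsto T_a$ be a measurable map from $A$ into a compact subset of $\Diff^\infty_m(M)$, the group of smooth diffeomorphisms preserving $m$. The set $A$ may be finite. Put $(\Omega,\bbP)=(A^\Z,\mu^\Z)$, let $\sigma$ be the shift, and write
\[
T^{(n)}_\om=T_{\om_{n-1}}\circ\dots\circ T_{\om_0},\qquad \tau(\om,x)=(\sigma\om,T_{\om_0}x).
\]
For a diffeomorphism $f$ and a nonzero covector $z=(x,\xi)$, let
\[
\hat f(z)=\big(fx,(D_xf^*)^{-1}\xi\big),\qquad J_f(z)=|(D_xf^*)^{-1}\xi|/|\xi|.
\]
Then $J_{f\circ g}=(J_f\circ\hat g)J_g$.

\begin{definition}\label{coexp}
The system is \emph{coexpanding on average in both time directions} if there are $N\ge1$ and $\lambda>0$ such that, for every nonzero covector $z$,
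\[
\int\log J_{T^{(N)}_\om}(z)\,d\bbP(\om)\ge\lambda
\quad\text{and}\quad
\int\log J_{(T^{(N)}_\om)^{-1}}(z)\,d\bbP(\om)\ge\lambda .
\]
\end{definition}

\begin{remark}
The first inequality is the coexpansion on average of \cite{DD}, and the second is the same condition for the maps $T_a^{-1}$. Each persists when $N$ is replaced by a multiple. They are equivalent if the law of $T_a$ is invariant under inversion. On surfaces, coexpansion is the uniform expansion condition of \cite{Chu}. For $d\ge2$ it is weak-$*$ open and dense among driving measures on a bounded open set of diffeomorphisms; see \cite{ES} and \cite[Section 1.1]{DD}. Both inequalities hold for finite families generating a Zariski dense subgroup of $\SL(d,\Z)$, acting on $\mathbb T^d$, and for their $C^1$-small conservative perturbations.
\end{remark}

A \emph{smooth cocycle} with values in $G$ is a measurable map $L\colon A\times M\to G$ such that $L(a,\cdot)$ is $C^\infty$ for every $a$.

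\subsection{Statement of the first main result}

\begin{theorem}\label{MT}
Suppose that the system is coexpanding on average in both time directions. Let $L$ be a smooth cocycle with values in $\GL(q,\R)$, and let $v\colon M\to\R^q$ be a measurable map such that
\[
v(T_ax)=L(a,x)v(x)\quad\text{for $\mu\times m$-a.e. }(a,x).
\]
Then $v$ agrees almost everywhere with a $C^\infty$ map.
\end{theorem}

\begin{remark}
The statement fails for a single Anosov map. If $T=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on $\mathbb T^2$ and $b(x)=\cos2\pi x_1$, then $w=-\sum_{n\ge0}2^{-n-1}b\circ T^n$ is not $C^1$, as its Fourier coefficients show. Yet $(w,1)$ is invariant under the cocycle $\left(\begin{smallmatrix}2&b\\0&1\end{smallmatrix}\right)$. This is the mechanism of \cite{dlL}.

Coexpansion also cannot be replaced by a purely measure-theoretic hypothesis, such as a spectral gap. The conservative actions of Katok and Lewis \cite{KL} are measurably isomorphic to the linear action of $\SL(d,\Z)$ on $\mathbb T^d$, and they preserve a hypersurface $Z$. Let $\varrho$ be smooth, positive off $Z$, and equal to $\operatorname{dist}(\cdot,Z)^2$ near $Z$. Then $\varrho/\varrho\circ T_a$ extends to a smooth positive cocycle, and $1/\varrho$ is an unbounded invariant section.
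\end{remark}

\begin{remark}
The theorem extends to cocycles on a vector bundle $V$, and hence to invariant tensor fields. Indeed, write $V\oplus V'\cong M\times\R^k$. If $f^*V\cong V$, then
\[
f^*V'\oplus\R^k\cong f^*V'\oplus f^*V\oplus V'\cong V'\oplus\R^k .
\]
So each of the finitely many maps used in the proof lifts to the trivial bundle $V\oplus V'\oplus\R^k$, extending its action on $V$.
\end{remark}

\subsection{Proof of Theorem~\ref{MT}: reduction to three propositions}
Take a large independent sample from $(A^N,\mu^N)$. Each sample point gives a composition $f$ of $N$ maps and a smooth matrix function $L_f$, and almost surely $v\circ f=L_fv$ a.e. By the law of large numbers for continuous functions on the unit cotangent bundle, we can choose the sample so that the averages of $\log J_f$ and of $\log J_{f^{-1}}$ over it are everywhere at least $\lambda/2$.

We add the inverses and the identity. This gives a finite set $S$ with an involution $a\mapsto a^{-1}$, and smooth pairs $(f_a,L_a)$, $a\in S$, such that
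\begin{equation}\label{sym}
f_{a^{-1}}=f_a^{-1},\qquad L_{a^{-1}}\circ f_a=L_a^{-1},\qquad v\circ f_a=L_av\ \text{ a.e.},
\end{equation}
and $\min_z\sum_{a\in S}\log J_{f_a}(z)>0$. Only these data will be used.

For a word $\gamma\in S^n$, let $f_\gamma$ and $L_\gamma$ be the corresponding composition and cocycle product, and put $J_\gamma=J_{f_\gamma}$. Thus $v\circ f_\gamma=L_\gamma v$. The symbols $\E$ and $\Pr$ refer to a uniformly distributed $\gamma\in S^n$. The inverse word $\gamma^{-1}$ has the same law as $\gamma$.

For small $t>0$ we have $\max_z|S|^{-1}\sum_aJ_a(z)^{-t}<1$. Iterating and applying Markov's inequality, we obtain $\kappa>0$ such that
\begin{equation}\label{LD}
\Pr\big(J_\gamma(z)\le e^{\kappa n}\big)\le e^{-\kappa n}\quad\text{for all $z$ and $n$.}
\end{equation}
By the chain rule and induction on $l$, there is $\Lambda\ge e^\kappa$, independent of $l$, such that for $\gamma\in S^n$ we have $\|Df_\gamma^{\pm1}\|,\|L_\gamma^{\pm1}\|\le\Lambda^n$ and
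\begin{equation}\label{der}
\|\nabla^lf_\gamma\|\le C_l\Lambda^{ln},\qquad \|\nabla^lL_\gamma^{\pm1}\|\le C_l\Lambda^{(l+1)n}\qquad(l\ge1).
\end{equation}
Higher derivatives are taken in a fixed finite atlas. Constants $C,C_l$ may change from line to line, but never depend on $n$ or on the small parameters $\rho$ and $h$.

For $0<p\le1$ write $\|u\|_p=(\int|u|^p)^{1/p}$, so that $\|\cdot\|_p^p$ is subadditive. For $s>0$ we write $v\in\cR(s,p)$ if $v\in L^p$ and, for all small $\rho>0$, there is a smooth $v_\rho\colon M\to\R^q$ with
\begin{equation}\label{Rsp}
\|v-v_\rho\|_p\le C\rho^s,\qquad\|v_\rho\|_{C^l}\le C_l\rho^{-l-d/p}\quad(l\ge0).
\end{equation}
We call the cocycle \emph{non-contracting} if for every $\ve>0$ there is $\delta>0$ with the following property. For all large $n$ there is a set $X_n$ with $m(M\setminus X_n)\le e^{-\delta n}$ such that
\begin{equation}\label{NC}
\Pr\big(|L_\gamma(x)\zeta|<e^{-\ve n}|\zeta|\big)\le e^{-\delta n}\quad\text{for all $x\in X_n$ and $\zeta\in\R^q$.}
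\end{equation}

Theorem~\ref{MT} follows from the next three statements, which hold for every cocycle and measurable section satisfying \eqref{sym}.

\begin{proposition}\label{A}
If $v\in L^p$ with $0<p\le1$, then $v\in\cR(s,p/4)$ for some $s>0$.
\end{proposition}

\begin{proposition}\label{B}
If the cocycle is non-contracting and $v\in\cR(s,p)$ for some $s,p$, then $v$ agrees a.e.\ with a smooth map.
\end{proposition}

\begin{proposition}\label{C}
The cocycle is non-contracting, and $v\in L^p$ for some $p>0$.
\end{proposition}

We construct the approximations in \eqref{Rsp} from finite differences. For functions on $\R^d$, let $\Delta_wu=u(\cdot+w)-u$. The following is a form of Jackson's inequality.

\begin{lemma}\label{jackson}
Let $0<p\le1$ and $r\ge1$. Let $\cB\subset\R^d$ be a ball of radius $\rho_0\le1$, let $u\in L^p(3\cB)$, and let $\rho\le\rho_0/r$. Then there is a smooth $u_\rho$ such that
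\[
\int_\cB|u-u_\rho|^p\le C\sup_{|w|\le\rho}\int_{2\cB}|\Delta_w^ru|^p,\qquad
\|u_\rho\|_{C^l}\le C_l\rho^{-l-d/p}\|u\|_{L^p(3\cB)},
\]
where the constants depend only on $d,p,r,l$.
\end{lemma}

\begin{proof}
Whitney's inequality for $0<p\le1$ \cite{SO,DL} states that, on any ball $D$, a best $L^p$ approximation $Q$ of $u$ by polynomials of degree less than $r$ satisfies
\[
\int_D|u-Q|^p\le C\sup_z\int_{D\cap(D-rz)}|\Delta_z^ru|^p .
\]
Take $D$ of radius $\rho/4r$, meeting $\cB$. Expanding the differences gives the identity
\[
\Delta_z^ru(y)=\sum_{j=1}^r(-1)^j\binom rj\big(\Delta^r_{jw}u(y+jz)-\Delta^r_{z+jw}u(y)\big).
\]
We take $p$-th powers and average over $|w|\le\rho/2r$, obtaining
\[
\int_D|u-Q|^p\le C\rho^{-d}\int_{|w|\le\rho}\int_D|\Delta_w^ru(y)|^p\,dy\,dw .
\]
Also $\int_D|Q|^p\le2\int_D|u|^p$. By scaling in the finite-dimensional space of polynomials, $|\nabla^lQ|\le C_l\rho^{-l-d/p}\|u\|_{L^p(D)}$ on $D$. Now cover $\cB$ by such balls with bounded overlap, and glue the polynomials with a partition of unity at scale $\rho$.
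\end{proof}

\subsection{Proof of Proposition~\ref{A}}
Let $\varphi\colon\R^q\to\R$ be the arctangent of one coordinate, and put $g=\varphi\circ v$. We will show that $g$ belongs to a Sobolev space of positive index.

\begin{lemma}\label{few}
There are $\alpha,C_*>0$ such that the following holds for all large $n$. There are disjoint measurable sets $E_1,\dots,E_K$ with $K\le e^{\kappa n/4}$, and real functions $\psi_{\gamma,j}$ with $|\psi_{\gamma,j}|\le2$ and $\Lip(\psi_{\gamma,j})\le e^{C_*n}$, such that
\[
\E\Big\|g\circ f_\gamma-\sum_{j=1}^K\psi_{\gamma,j}1_{E_j}\Big\|_{L^2}^2\le Ce^{-\alpha n}.
\]
\end{lemma}

\begin{proof}
Fix $\alpha>0$ with $\alpha q(3/2+2/p)<\kappa/4$, and let $k=\lceil e^{\alpha n}\rceil$. Take independent random words $\gamma_0,\dots,\gamma_k\in S^n$ and put
\[
\Theta_i=L_{\gamma_i}^{\mathsf T}L_{\gamma_i},\qquad\Theta=\Theta_1+\dots+\Theta_k .
\]
We use the leverage score argument of \cite{CLM}. At each $x$, the $k+1$ nonnegative numbers $\tr((\Theta+\Theta_0)^{-1}\Theta_i)$ have the same law and sum to $q$. So the one with $i=0$ exceeds $1/2$ with probability at most $2q/k$. When it does not, $\Theta_0\le(\Theta+\Theta_0)/2$, that is, $\|L_{\gamma_0}\Theta^{-1/2}\|\le1$. By Fubini's theorem we can fix $\gamma_1,\dots,\gamma_k$ so that
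\begin{equation}\label{lev}
(m\times\Pr)\big\{(x,\gamma):\|L_\gamma(x)\Theta(x)^{-1/2}\|>1\big\}\le2q/k .
\end{equation}

Let $\bar v=\Theta^{1/2}v$. Then $|\bar v|^2=\sum_{i=1}^k|v\circ f_{\gamma_i}|^2$, and hence
\begin{equation}\label{tight}
m\{|\bar v|>k^{1/2+2/p}\}\le k\,m\{|v|>k^{2/p}\}\le C/k .
\end{equation}
Divide the ball of radius $k^{1/2+2/p}$ in $\R^q$ into $K\le Ck^{q(3/2+2/p)}$ Borel pieces of diameter at most $1/k$. Let $\zeta_j$ be a point of the $j$-th piece, let $E_j$ be the preimage of that piece under $\bar v$, and define
\[
\psi_{\gamma,j}(x)=\varphi\big(L_\gamma(x)\Theta(x)^{-1/2}\zeta_j\big).
\]
The Lipschitz bound follows from \eqref{der} and $\Theta\ge\Lambda^{-2n}I$. We have $g\circ f_\gamma=\varphi(L_\gamma\Theta^{-1/2}\bar v)$, and $\varphi$ is $1$-Lipschitz. So the difference in the statement is at most $1/k$ outside the sets in \eqref{lev} and \eqref{tight}, and it is at most $\pi$ everywhere.
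\end{proof}

We now fix a semiclassical quantization $\Op=\Op_h$ on $M$, and let $U_\gamma u=u\circ f_\gamma$, a unitary operator on $L^2(m)$. We use the following standard estimates \cite[Chapters 4, 9 and 14]{Zw}. There is an integer $N_0$ such that, writing $[b]=\max_{l\le N_0}\sup\langle\xi\rangle^{N_0}|\nabla^lb|$, for real $b,b'\in C_c^\infty(T^*M)$, $a\in S$ and Lipschitz $\psi$ we have
\begin{gather*}
\|\Op(b)\|\le C\sup|b|+Ch^{1/2}[b],\qquad\|\Op(b)^*-\Op(b)\|\le Ch[b],\\
\|\Op(b)\Op(b')-\Op(bb')\|\le Ch[b][b'],\\
\|U_a\Op(b)U_a^{-1}-\Op(b\circ\hat f_a)\|\le Ch[b],\qquad\|\Op(b)\psi-\psi\Op(b)\|\le Ch[b]\Lip(\psi).
\end{gather*}
The last one is Schur's test applied to the kernel. Fix $\beta_0\in C_c^\infty((0,\infty),[0,1])$ equal to $1$ on $[1,2]$, and let $\beta(x,\xi)=\beta_0(|\xi|)$. The next lemma adapts the symbol averaging of \cite{DD,BFPS} to times of order $\log(1/h)$.

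\begin{lemma}\label{decor}
There is $c_1>0$ such that the following holds for small $h$ and $n=\lfloor c_1\log(1/h)\rfloor$. If $\|u\|_{L^2}\le1$, and the real functions $\psi_\gamma$ satisfy $|\psi_\gamma|\le2$ and $\Lip(\psi_\gamma)\le e^{C_*n}$, then
\[
\E\,\big|\langle U_\gamma\Op(\beta)g,\psi_\gamma u\rangle\big|\le Ce^{-\kappa n/2}.
\]
\end{lemma}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
b_\gamma=(\beta\circ\hat f_\gamma)\,\chi(J_\gamma),\qquad
b'_\gamma=\beta-b_\gamma\circ\hat f_\gamma^{-1}=\beta\cdot\big(1-\chi(1/J_{\gamma^{-1}})\big).
\]
These symbols take values in $[0,1]$ and are supported in $\{J_\gamma\le2\}$ and $\{J_{\gamma^{-1}}\le1\}$, respectively. By \eqref{LD}, applied to $\gamma$ and to $\gamma^{-1}$, both $\E b_\gamma^2$ and $\E b_\gamma'^2$ are everywhere at most $e^{-\kappa n}$.

By \eqref{der}, these symbols and their transports by words of length at most $n$ satisfy $[\,\cdot\,]\le e^{Cn}$. Therefore
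\[
\E\|\Op(b_\gamma)u\|^2=\langle\Op(\E b_\gamma^2)u,u\rangle+O(he^{Cn})\le Ce^{-\kappa n}+h^{1/2}e^{Cn},
\]
and the same bound holds for $\E\|\Op(b_\gamma')g\|^2$. Applying the conjugation estimate one letter at a time gives
\[
U_\gamma\Op(\beta)=U_\gamma\Op(b'_\gamma)+\Op(b_\gamma)U_\gamma+O(he^{Cn}).
\]
We move $\Op(b_\gamma)$ to the other side of the inner product and commute it with $\psi_\gamma$:
\[
\langle U_\gamma\Op(\beta)g,\psi_\gamma u\rangle
=\langle U_\gamma\Op(b'_\gamma)g,\psi_\gamma u\rangle+\langle\psi_\gamma U_\gamma g,\Op(b_\gamma)u\rangle+O(he^{Cn}).
\]
Choose $c_1$ so small that $h^{1/2}e^{Cn}\le e^{-\kappa n}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Since $U_\gamma$ is unitary, $\langle\Op(\beta)g,g\rangle=\E\langle U_\gamma\Op(\beta)g,g\circ f_\gamma\rangle$. Insert the approximation from Lemma~\ref{few}, and apply Lemma~\ref{decor} to each $u=1_{E_j}$. This gives
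\[
|\langle\Op(\beta)g,g\rangle|\le CKe^{-\kappa n/2}+Ce^{-\alpha n/2}\le Ch^{4s}
\]
for some $s\in(0,1/4)$. The function $\beta_0$ of $h\sqrt{-\Delta_M}$ differs from $\Op(\beta)$ by $O(h)$ in norm \cite[Chapter 14]{Zw}, where $\Delta_M$ is the Laplacian. So the spectral mass of $g$ at frequencies in $[1/h,2/h]$ is $O(h^{4s})$, and $g$ lies in the Sobolev space $H^s$. In coordinate balls this gives $\|\Delta_wg\|_{L^2}\le C|w|^s$.

The corresponding coordinate of $v$ is $\tan g$, and
\[
|\Delta_w\tan g(y)|\le\big(1+|v(y)|^2+|v(y+w)|^2\big)\,|\Delta_wg(y)|.
\]
Since $v\in L^p$, the Cauchy--Schwarz inequality gives $\|\Delta_w\tan g\|_{p/4}\le C|w|^s$. This holds for each coordinate. Lemma~\ref{jackson} with $r=1$ and a fixed partition of unity now give $v\in\cR(s,p/4)$. \qed

\subsection{Proof of Proposition~\ref{B}}
We first replace the random words by a bounded number of fixed ones.

\begin{lemma}\label{words}
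For every $\ve>0$ there are integers $k_1,k_2$ and $\delta>0$ with the following property. For all large $n$ there are words $\gamma_{ij}\in S^n$, $1\le i\le k_1$, $1\le j\le k_2$, and a set $Z_n$ with $m(M\setminus Z_n)\le e^{-\delta n}$, such that:
\begin{enumerate}
\item for each $i$, every $w\in T_xM$ can be written as $w=\sum_jw_{ij}$ with
\[
|D_xf_{\gamma_{ij}}w_{ij}|\le2e^{-\kappa n}|w|,\qquad|w_{ij}|\le2\Lambda^n|w|;
\]
\item for all $x\in Z_n$, all $\zeta\in\R^q$ and every choice of indices $j(1),\dots,j(k_1)$,
\[
|\zeta|\le2e^{\ve n}\max_i|L_{\gamma_{i,j(i)}}(x)\zeta|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_0$ and $X_n$ be given by \eqref{NC}. By \eqref{der} there are nets in the unit cotangent bundle and in the unit sphere of $\R^q$, with at most $e^{C'n}$ points, such that replacing a point by the nearest net point changes $J_\gamma$ and $|L_\gamma(x)\zeta|$ by at most $e^{-\ve n}/2$. Take $k_2\ge(C'+1)/\kappa$ and $k_1\ge(C'+1)/\delta_0$, and choose the words independently at random.

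By \eqref{LD} and a union bound, with probability at least $1-k_1e^{-n}$ we have $\max_jJ_{\gamma_{ij}}\ge e^{\kappa n}/2$ everywhere, for every $i$. Similarly, for a fixed $x\in X_n$, assertion (2) fails at $x$ with probability at most $k_2^{k_1}e^{-n}$. By Fubini's theorem and Markov's inequality, some choice of words satisfies the first property and satisfies (2) on $X_n$ outside a set of measure $2k_2^{k_1}e^{-n}$.

To deduce (1), consider the map $(z_j)_j\mapsto\sum_j(D_xf_{\gamma_{ij}})^{-1}z_j$ from the orthogonal sum of the spaces $T_{f_{\gamma_{ij}}x}M$ to $T_xM$. Its adjoint is bounded below by $e^{\kappa n}/2$. Hence it has a right inverse of norm at most $2e^{-\kappa n}$.
\end{proof}

Put $c=1/(10\log\Lambda)$ and $\theta=1+c\kappa/4$. These numbers do not depend on $s$ or $p$.

\begin{lemma}\label{boot}
If $v\in\cR(s,p)$, then $v\in\cR(\theta s,p')$ for some $p'\in(0,p]$. If $s\ge4\kappa^{-1}\log\Lambda$, one can take $p'=p$.
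\end{lemma}

\begin{proof}
Apply Lemma~\ref{words} with $\ve=\kappa s/4$. For small $\rho$ set
\[
n=\lfloor c\log(1/\rho)\rfloor,\qquad\eta=e^{-\kappa n/2},\qquad\rho_0=\rho^{3/4},\qquad\rho_1=\eta\rho .
\]
Then $\Lambda^n\le\rho^{-1/10}$ and $\rho^{1/20}\le\eta\le C\rho^{c\kappa/2}$. Fix an integer $r$ so large that
\begin{equation}\label{r}
\Lambda^{2n}\rho_1^{-d/p}\eta^r\le\rho_1^s
\end{equation}
for all small $\rho$, and let $R=rk_1k_2$.

Fix $x\in M$ and write $v_x=v\circ\exp_x$. If the ball $B(x,\rho_0)$ meets $Z_n$, let $x'$ be a point of the intersection and put $\mathsf A=e^{\ve n}$. Otherwise put $x'=x$ and $\mathsf A=\Lambda^n$. In both cases
\begin{equation}\label{sel}
|\zeta|\le2\mathsf A\max_i|L_{\gamma_{i,j(i)}}(x')\zeta|
\end{equation}
for all $\zeta$ and all choices of $j(i)$.

\smallskip
\emph{Step 1: splitting a difference.} Let $w\in T_xM$ with $|w|\le\rho$, and let $w_{ij}$ be as in Lemma~\ref{words}(1). Denote translation by $z$ by $\mathsf t_z$. For each $i$,
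\[
\Delta_w=\sum_{j=1}^{k_2}\mathsf t_{w_{i1}+\dots+w_{i,j-1}}\Delta_{w_{ij}},
\]
and all these operators commute. In each term of the expansion of $\Delta_w^{rk_2}$, some index $j$ occurs at least $r$ times. We multiply these expansions over $i=1,\dots,k_1$ and write the surplus differences in terms of translations. This expresses $\Delta_w^R$ as a sum of a bounded number of operators
\[
\pm\,\mathsf t_z\prod_{i=1}^{k_1}\Delta^r_{w_{i,j(i)}},\qquad|z|\le C\Lambda^n\rho .
\]
Apply \eqref{sel} to the value of each such operator on $v_x$ at a point $y$. In the $i$-th term of the maximum, expand all factors other than the $i$-th. We obtain
\begin{equation}\label{split}
|\Delta_w^Rv_x(y)|\le C\mathsf A\sum_{i,j}\sum_{z\in\mathcal Z}\big|L_{\gamma_{ij}}(x')\,\Delta^r_{w_{ij}}v_x(y+z)\big|.
\end{equation}
Here $\mathcal Z$ is a set of boundedly many vectors of length at most $C\Lambda^n\rho=o(\rho_0)$, and it does not depend on $y$.

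\smallskip
\emph{Step 2: a contracted direction.} Fix $\gamma=\gamma_{ij}$ and $w'=w_{ij}$. By invariance,
\begin{equation}\label{two}
v=L_\gamma^{-1}\cdot(v-v_{\rho_1})\circ f_\gamma+L_\gamma^{-1}\cdot v_{\rho_1}\circ f_\gamma .
\end{equation}
For the first term we use that $\|L_\gamma(x')L_\gamma(x'')^{-1}\|\le1+C\Lambda^{3n}\rho_0\le2$ for all $x''\in B(x,3\rho_0)$.

For the second term, let $|y|\le3\rho_0$ and consider the curve
\[
\Gamma(t)=f_\gamma\big(\exp_x(y+tw')\big),\qquad0\le t\le r .
\]
By Lemma~\ref{words}(1) and \eqref{der},
\[
|\Gamma'|\le Ce^{-\kappa n}\rho+C\Lambda^{2n}\rho_0|w'|\le C\rho_1\eta,
\]
and for $l\ge2$,
\[
|\Gamma^{(l)}|\le C_l(\Lambda^{2n}\rho)^l\le C_l\rho^{4l/5}\le C_l\rho_1\eta^l .
\]
Thus \eqref{Rsp} and the chain rule bound the $l$-th derivative of $v_{\rho_1}\circ\Gamma$ by $C_l\rho_1^{-d/p}\eta^l$, for every $l\ge0$. The $l$-th derivative of $t\mapsto L_\gamma^{-1}(\exp_x(y+tw'))$ is at most $C_l\Lambda^n(\Lambda^{2n}\rho)^l\le C_l\Lambda^n\eta^l$. An $r$-th difference is bounded by the supremum of the $r$-th derivative. So, by \eqref{r}, the second term of \eqref{two} contributes at most $C\rho_1^s$ to $|L_\gamma(x')\Delta^r_{w'}v_x(y)|$.

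Let $W=\sum_{i,j}|(v-v_{\rho_1})\circ f_{\gamma_{ij}}|^p$. Since the maps preserve $m$, we have $\int W\,dm\le C\rho_1^{sp}$. Taking $p$-th powers in \eqref{split} and integrating, we get
\begin{equation}\label{local}
\sup_{|w|\le\rho}\int_{|y|<2\rho_0}|\Delta_w^Rv_x(y)|^p\,dy\le C\mathsf A^p\int_{B(x,3\rho_0)}(W+\rho_1^{sp})\,dm .
\end{equation}

\smallskip
\emph{Step 3: gluing.} Let $x$ range over a maximal $\rho_0/2$-separated subset of $M$. The balls $B(x,3\rho_0)$ have bounded overlap. On each $B(x,\rho_0)$, Lemma~\ref{jackson} gives a smooth approximation of $v$ whose error is controlled by \eqref{local}. Glue these approximations with a partition of unity at scale $\rho_0$. The resulting map $\tilde v_\rho$ satisfies the derivative bounds in \eqref{Rsp}. Every ball that meets $Z_n$ has $\mathsf A=e^{\ve n}$, and therefore
\[
\|v-\tilde v_\rho\|_{L^p(Z_n)}\le Ce^{\ve n}\rho_1^s,\qquad
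\|v-\tilde v_\rho\|_{L^p(M)}\le C\max(\Lambda^n,e^{\ve n})\rho_1^s .
\]
Note that $e^{\ve n}\rho_1^s=\rho^se^{-\kappa sn/4}\le C\rho^{\theta s}$. If $s\ge4\kappa^{-1}\log\Lambda$, then $\Lambda^n\le e^{\ve n}$ and $v\in\cR(\theta s,p)$.

Otherwise choose $p'<p$ with $\delta(1/p'-1/p)\ge\log\Lambda$. H\"older's inequality gives
\[
\|v-\tilde v_\rho\|_{L^{p'}(M\setminus Z_n)}\le e^{-\delta n(1/p'-1/p)}\|v-\tilde v_\rho\|_{L^p(M)}\le C\rho^{\theta s}.
\]
Together with the bound on $Z_n$, this shows that $v\in\cR(\theta s,p')$.
\end{proof}

Finitely many applications of Lemma~\ref{boot} bring $s$ above $4\kappa^{-1}\log\Lambda$. Hence there is a single $p>0$ such that $v\in\cR(s,p)$ for every $s$. Given $s$, put $u_j=v_{2^{-j-1}}-v_{2^{-j}}$. Then $\|u_j\|_p\le C2^{-js}$ and $\|u_j\|_{C^l}\le C_l2^{j(l+d/p)}$. Every smooth $u$ satisfies
\[
\|u\|_\infty^{p+d}\le C\|u\|_p^p\|u\|_{C^1}^d,\qquad\|u\|_{C^l}^2\le C_l\|u\|_\infty\|u\|_{C^{2l}} .
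\]
The first inequality holds because $|u|\ge\|u\|_\infty/2$ on a ball of radius comparable to $\|u\|_\infty/\|u\|_{C^1}$, and the second is the usual interpolation inequality. For any given $l$, taking $s$ large therefore makes $\sum_ju_j$ converge in $C^l$. Since $v_{2^{-j}}\to v$ in $L^p$, the map $v$ agrees a.e.\ with a $C^l$ map for every $l$. \qed

\subsection{Proof of Proposition~\ref{C}}
We use the following theorem of DeWitt and Dolgopyat \cite{DD}: \emph{if a compactly supported measure on $\Diff^\infty_m(M)$ and its inverse are both coexpanding on average, then the operator which averages $u\circ f$ over $f$ has essential spectral radius less than $1$ on $L^2(m)$.} It applies to the self-adjoint operator $\cP=|S|^{-1}\sum_aU_a$.

If $X$ is invariant under all the maps $f_a$, then $1_X$ is a bounded invariant section of the trivial cocycle, which is clearly non-contracting. By Propositions~\ref{A} and~\ref{B} it agrees a.e.\ with a smooth function, so $m(X)\in\{0,1\}$. Thus $m$ is ergodic and $1$ is a simple eigenvalue of $\cP$. Since $S$ contains the identity, $-1$ is not an eigenvalue. Hence there is $\vartheta<1$ such that
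\begin{equation}\label{gap}
\|\cP u\|_{L^2}\le\vartheta\|u\|_{L^2}\quad\text{whenever}\quad\int u\,dm=0 .
\end{equation}

\emph{Integrability.} This is the concentration argument of Gromov and Milman \cite{GM}. The function $V=\log(1+|v|)$ satisfies $|V\circ f_a-V|\le\log\Lambda$. Choose $t$ so that $X=\{V\le t\}$ has measure at least $1/2$, and let $Y=\{V>t+n\log\Lambda\}$. Then $\langle\cP^n1_X,1_Y\rangle=0$, so \eqref{gap} gives $m(X)m(Y)\le\vartheta^n\sqrt{m(X)m(Y)}$. Thus $m(Y)\le2\vartheta^{2n}$, and $v\in L^p$ for small $p$.

\smallskip
\emph{No contraction in the mean.} Fix $\ve>0$, and define
\[
\phi_k(x)=\min_{|\zeta|=1}|S|^{-k}\sum_{\gamma\in S^k}\log|L_\gamma(x)\zeta| .
\]
We claim that $\int\phi_k\,dm\ge-\ve k/4$ for some $k$. The proof follows Furstenberg and Kifer \cite{FK}.

Suppose the claim fails. Consider the Markov chain $(x,[\zeta])\mapsto(f_ax,[L_a(x)\zeta])$ on $M\times\R P^{q-1}$. Start it with $x$ distributed according to $m$ and with a measurably chosen minimizer $\zeta(x)$, and average its first $k$ distributions. A weak limit as $k\to\infty$ is a stationary measure $\nu$, projecting to $m$, for which
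\[
\ell:=\int|S|^{-1}\sum_a\log\frac{|L_a(x)\zeta|}{|\zeta|}\,d\nu<0 .
\]
We may replace $\nu$ by an ergodic component with $\ell<0$; since $m$ is ergodic, we can choose one that still projects to $m$.

Let $V_x$ be the smallest linear subspace carrying the conditional measure $\nu_x$. Stationarity gives $L_a(x)V_x\subset V_{f_ax}$ a.e., and applying this to $a^{-1}$ gives equality. By Birkhoff's theorem, for a.e.\ $x$ the space $V_x$ has a basis of vectors whose exponent is almost surely $\ell$. By Hadamard's inequality, $|\det(L_\gamma(x)|V_x)|$ almost surely decays at least like $e^{n(\ell+o(1))}$. Fatou's lemma then gives
\[
\sum_{a\in S}\int\log|\det(L_a(x)|V_x)|\,dm(x)<0 .
\]
But the terms for $a$ and $a^{-1}$ cancel, by \eqref{sym} and the invariance of $m$. This proves the claim.

\smallskip
\emph{Large deviations.} Fix $k$ as in the claim. Cut a word of length $n$ into $l=\lfloor n/k\rfloor$ blocks of length $k$ and a remainder. Let $x_j$ be the image of $x$ after $j$ blocks. During the next block, the increment of the logarithm of the norm of the image of $\zeta$ is bounded, and its conditional mean is at least $\phi_k(x_j)$. By Azuma's inequality, uniformly in $x$ and in the unit vector $\zeta$,
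\begin{equation}\label{azuma}
\log|L_\gamma(x)\zeta|\ge\sum_{j<l}\phi_k(x_j)-\ve n/4-k\log\Lambda
\end{equation}
outside an event of exponentially small probability.

Put $\psi=\int\phi_k\,dm-\phi_k$. By \eqref{gap} and analytic perturbation theory, the self-adjoint twisted operator $e^{t\psi/2}\cP^ke^{t\psi/2}$ has norm $1+O(t^2)$ for small real $t$. Hence
\[
\int\E\exp\Big(t\sum_{j<l}\psi(x_j)\Big)\,dm\le C(1+Ct^2)^l .
\]
Taking $t>0$ small, we see that the event $\sum_{j<l}\phi_k(x_j)<-\ve n/2$ has exponentially small $m\times\Pr$ measure. This event does not involve $\zeta$. By Markov's inequality, its conditional probability given $x$ is exponentially small outside an exponentially small set of points $x$. Combined with \eqref{azuma}, this gives \eqref{NC}. The proofs of Proposition~\ref{C} and of Theorem~\ref{MT} are complete. \qed

\section{The cohomological equation}

\subsection{Statement of the second main result}
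We keep the setting of Section~\ref{setting}, and assume that the system is coexpanding on average in both time directions.

\begin{theorem}\label{MT2}
Let $G$ be a closed subgroup of $\GL(q,\R)$, and let $F,B$ be smooth cocycles with values in $G$. Let $H\colon\Omega\times M\to G$ be a measurable map such that
\begin{equation}\label{FHB}
F(\om_0,x)=H(\tau(\om,x))\,B(\om_0,x)\,H(\om,x)^{-1}\quad\text{for $\bbP\times m$-a.e. }(\om,x).
\end{equation}
Assume one of the following:
\begin{enumerate}
\item $B$ takes values in a compact subgroup of $G$, for instance $B\equiv I$;
\item $H$ does not depend on $\om$.
\end{enumerate}
Then there is a $C^\infty$ map $H_0\colon M\to G$ such that $H(\om,x)=H_0(x)$ almost everywhere.
\end{theorem}

\begin{remark}
Some assumption of this kind is needed. Let $F=B$ be the derivative cocycle of a Zariski dense linear action on $\mathbb T^2$. The map which multiplies the two Oseledets lines by $2$ and $1/2$ solves \eqref{FHB} and depends on $\om$.
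\end{remark}

The group $(\R,+)$ is a closed subgroup of $\GL(2,\R)$, so the theorem covers real cocycles. This gives a smooth counterpart, for the annealed variance, of the variance criterion in \cite{BDH}.

\begin{corollary}\label{var}
Let $F$ be a bounded smooth real cocycle with $\int F\,d\mu\,dm=0$, and let $S_nF(\om,x)=\sum_{j<n}F(\om_j,T^{(j)}_\om x)$. Then the limit
\[
\Sigma^2=\lim_{n\to\infty}\frac1n\int(S_nF)^2\,d\bbP\,dm
\]
exists, and the following are equivalent:
\begin{enumerate}
\item $\Sigma^2=0$;
\item $F=H\circ\tau-H$ a.e., for some measurable $H\colon\Omega\times M\to\R$;
\item there is $H_0\in C^\infty(M)$ such that $F(a,\cdot)=H_0\circ T_a-H_0$ for $\mu$-a.e.\ $a$.
\end{enumerate}
In particular, if $A$ is finite and $\mu$ has full support, then $\Sigma^2>0$ as soon as $S_nF(\om,x)\ne0$ for a single triple $(n,\om,x)$ with $T_\om^{(n)}x=x$.
\end{corollary}

\subsection{Proofs of Theorem~\ref{MT2} and Corollary~\ref{var}}

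\begin{proof}[Proof of Theorem~\ref{MT2}]
We first show that (1) implies (2). Let $\om'$ be obtained from $\om$ by resampling its negative coordinates independently. The $n$-step products $F^{(n)}$ and $B^{(n)}$ are the same at $(\om,x)$ and at $(\om',x)$, so \eqref{FHB} gives
\[
H(\tau^n(\om,x))^{-1}H(\tau^n(\om',x))=B^{(n)}\,H(\om,x)^{-1}H(\om',x)\,(B^{(n)})^{-1}.
\]
Since the maps preserve $m$, the left side has the law of $H(\om,x)^{-1}H(\om'',x)$, where $\om''$ is resampled only at the coordinates below $-n$. Approximating $H$ in probability by functions of $x$ and finitely many coordinates, we see that this tends to $I$ in probability. As $B^{(n)}$ stays in a compact group, $H(\om,x)=H(\om',x)$ almost surely. The same argument with $\tau^{-n}$ shows that $H$ does not depend on the nonnegative coordinates either.

Now assume (2). Then $H$ is an invariant section of the linear cocycle $X\mapsto FXB^{-1}$ on matrices, and $H^{-1}$ is an invariant section of $X\mapsto BXF^{-1}$. By Theorem~\ref{MT} both have smooth versions, and by continuity these are inverse to each other everywhere. Since $G$ is closed, they take values in $G$.
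\end{proof}

\begin{proof}[Proof of Corollary~\ref{var}]
Let $\cP_\mu u=\int u\circ T_a\,d\mu(a)$. A fixed vector of $\cP_\mu$ in $L^2$ is invariant under almost every $T_a$, by strict convexity. It is therefore constant, by Theorem~\ref{MT} applied to the indicators of its sublevel sets. By the theorem of \cite{DD} quoted above, $I-\cP_\mu$ is Fredholm of index zero. So it is invertible on functions of mean zero.

Solve $\psi-\cP_\mu\psi=\int F(a,\cdot)\,d\mu(a)$ in $L^2$, and put
\[
\mathcal M(a,x)=F(a,x)+\psi(T_ax)-\psi(x).
\]
Then $\int\mathcal M(a,x)\,d\mu(a)=0$, so $S_n\mathcal M$ is a martingale with stationary increments. It differs from $S_nF$ by a term bounded in $L^2$. Hence $\Sigma^2=\int\mathcal M^2\,d\mu\,dm$, and (1) implies (2) with $H=-\psi$. Theorem~\ref{MT2} shows that (2) implies (3). Finally, (3) makes $S_nF$ bounded, which gives (1). The last assertion follows by summing the identity in (3) along the closed orbit.
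\end{proof}

\section{Application to lattice actions}

Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\ge3$, acting smoothly and ergodically on $(M,m)$. Let $\alpha\colon\Gamma\times M\to\GL(q,\R)$ be a cocycle, smooth in $x$. Zimmer's superrigidity theorem, in the form of \cite[Theorem 1.4]{FM}, provides a continuous homomorphism $\pi\colon\SL(n,\R)\to\GL(q,\R)$, a compact group $K$ centralizing its image, and a measurable map $H\colon M\to\GL(q,\R)$ such that
\begin{equation}\label{zimmer}
H(\gamma x)^{-1}\alpha(\gamma,x)H(x)\in\pi(\gamma)K\quad\text{a.e.}
\end{equation}
Regularity of $H$ has been studied under Anosov hypotheses, or on an open dense set; see \cite{GS,FL}. We obtain it on all of $M$, for every cocycle.

\begin{corollary}\label{super}
Let $\Gamma$ act on $M$ by smooth diffeomorphisms preserving $m$. Suppose that some finitely supported symmetric measure on $\Gamma$ is coexpanding on average. Then the action is ergodic, and for every $\alpha$ as above the map $x\mapsto H(x)K$ agrees a.e.\ with a $C^\infty$ map $\Phi\colon M\to\GL(q,\R)/K$. It satisfies
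\[
\Phi(\gamma x)=\alpha(\gamma,x)\Phi(x)\pi(\gamma)^{-1}\quad\text{for all $\gamma$ and $x$.}
\]
\end{corollary}

\begin{proof}
Ergodicity is the case of Theorem~\ref{MT} in which the cocycle is trivial. Let $\mathcal V$ be the space of polynomials of degree at most $k$ in the entries of $g$ and $g^{-1}$ which are invariant under right multiplication of $g$ by $K$. The invariant polynomials of a compact group separate its orbits and are finitely generated. So for large $k$, evaluation defines an injective map $\iota\colon\GL(q,\R)/K\to\mathcal V^*$.

This map is equivariant under $\GL(q,\R)$, hence an immersion. It is proper, because $\mathcal V$ contains $|g|^2+|g^{-1}|^2$ for a $K$-invariant Euclidean norm. Thus it is an embedding with closed image.

Left multiplication by $\alpha(\gamma,x)$ and right multiplication by $\pi(\gamma)^{-1}$ act linearly on $\mathcal V$. By \eqref{zimmer}, $\iota(H(x)K)$ is an invariant section of the resulting smooth cocycle on $\mathcal V^*$. It has a smooth version by Theorem~\ref{MT}, and this version takes values in the image of $\iota$. The identity holds almost everywhere, and hence everywhere by continuity.
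\end{proof}

\end{document}
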